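\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\Z}{\mathcal Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\WW}{\mathbb W}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\ox}{\otimes}
\newcommand{\tr}{\operatorname{tr}}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\title[Global invariants of AHS structures]{Global invariants of manifolds with almost Hermitian symmetric structures}
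\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper deals with those curvature integrals on manifolds with almost Hermitian symmetric structures which do not depend on the choice of a connection belonging to the structure. In conformal geometry, the conjecture of Deser and Schwimmer, proved by Alexakis, says that the integrand is the sum of a local invariant, a characteristic form and a divergence. We prove this decomposition for projective structures in all dimensions, by a short argument which covers the conformal case too. We then show that it is false in each of the three remaining classical series. For almost Grassmannian, almost Lagrangian and almost spinorial structures in infinitely many dimensions, we construct global invariants which are not sums of characteristic numbers and integrals of local invariants. Their number grows without bound with the dimension.
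\end{abstract}

\maketitle

\section{Introduction}

Conformal and projective structures are the two classical members of a larger family, the almost Hermitian symmetric (AHS) structures. Each of these comes with a class of linear connections, and one wants to know all quantities which are built from one connection but depend on the class only. The calculus of \v Cap, Slov\'ak and Sou\v cek \cite{CSS1,CSS2,CSS3} is designed for expressions which have this property at each point. Other important expressions, such as the $Q$-curvature, acquire it only after integration. We call them global invariants, and we ask whether the pointwise theory accounts for all of them.

Local invariants, characteristic forms and divergences are evidently global invariants. Deser and Schwimmer \cite{DS} conjectured that these three types span everything in conformal geometry of even dimension. Alexakis proved this in the monograph \cite{A} and its companion papers. An algebraic approach in all dimensions, based on descent equations, is due to Boulanger, Fran\c cois and Lazzarini \cite{BFL}, following \cite{Bo}. Hirachi \cite{H} proposed a version for CR geometry in which only pseudo-Einstein scales are admitted. There are counterexamples to it, see \cite{CT} and the references there, but their integrals do change under general changes of scale. We know of no earlier results for the other AHS structures.

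We show that the answer separates the five classical series of AHS structures into two groups. The decomposition holds for projective and conformal structures in every dimension (Theorem \ref{main1}). For the conformal statement we claim only the proof as new. The decomposition \emph{fails} for almost Grassmannian structures of type $(p,q)$ whenever $p,q\ge3$ and $pq\ge16$ is even. It also fails for almost Lagrangian and almost spinorial structures modelled on $r\times r$ matrices, whenever $r\ge8$ and the dimension is divisible by four (Theorem \ref{main2}). The new invariants are parametrized by invariant polynomials, and they are new as functionals, not just as integrands. The cases left undecided are listed in \ref{rem}.

We turn a global invariant into a closed natural form on the Cartan bundle by descent, as in \cite{An,W,Bo}. We then study its leading term at the flat model, as is customary in parabolic invariant theory \cite{BEG}. The new invariants arise by dividing certain characteristic classes of degree $\dim M+2$ by the first Chern class. The division is made possible by a vanishing theorem, whose proof is in the spirit of Auslander's depth formula \cite{Au}.

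Section 2 fixes the setting and contains the descent. Sections 3 to 5 supply the algebra: the linearization, the characteristic classes and two results on Lie algebra cohomology. The main theorems are proved in Section 6. One dimension count has to be done case by case, and it is given in the appendix.

\section{Natural forms on Cartan bundles}

The facts on AHS structures which we use can be found in \cite{CSS1,CSS2} or \cite{CS}.

\subsection{AHS structures}
Let $\g=\g_{-1}\oplus\g_0\oplus\g_1$ be a real $|1|$-graded Lie algebra with simple complexification, and let $n=\dim\g_{-1}\ge2$. Then $\g_0=\kk\oplus\mathbb RE$, where $\kk$ is semisimple and $E$ is the grading element. The invariant form is normalized by $(E,E)=1$. Let $G$ be a connected group with finite center and Lie algebra $\g$. Let $P\supset G_0\supset K$ be the connected subgroups with Lie algebras $\g_0\oplus\g_1$, $\g_0$ and $\kk$. Thus $G/P$ is compact and our manifolds are oriented.

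Consider a principal $P$-bundle $\G\to M$ with a Cartan connection $\om=\om_{-1}+\om_0+\om_1$. We write $\ka=\ka_{-1}+\ka_0+\ka_1$ both for the curvature form and for the curvature function. The invariant differential $\nabla^\om$ is the derivative along the vector fields $\om^{-1}(x)$, $x\in\g_{-1}$. For $u\in\G$ and small $x$, let $s_u(x)$ be the image of $u$ under the time one flow of $\om^{-1}(x)$. An AHS structure is the same thing as a normal Cartan connection.

\subsection{Local and global invariants}
A \emph{scale} is a positive volume form on $M$. Its logarithm, suitably normalized, is a function $f$ on $\G$ with $df(\om^{-1}(A))=(E,A)$ for $A\in\g_0\oplus\g_1$. The equations $f=0$, $\nabla^\om f=0$ define a $K$-subbundle of $\G$, that is, a section $\sigma$ of $\G/K\to M$. On this subbundle, $\om_0$ is the connection $\nabla$ which belongs to the structure and preserves the scale. Moreover $\om_1=\mathsf P\circ\om_{-1}$, where $\mathsf P$ is the rho-tensor.

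A \emph{natural $p$-form} is a $G_0$-equivariant polynomial, with values in $\Lambda^p\g_{-1}^*$, in the torsion and curvature of $\nabla$ and their iterated covariant derivatives. We allow complex coefficients. A natural $n$-form $L$ is called
\begin{itemize}
\item a \emph{divergence} if $L=d\beta$ for a natural form $\beta$;
\item a \emph{local invariant} if it does not depend on the scale;
\item a \emph{global invariant} if $\int_ML$ does not depend on the scale, for every compact $M$ with an AHS structure of the given type.
\end{itemize}
We call $L$ \emph{decomposable} if it is the sum of a local invariant, a Chern--Weil form of $\nabla$ and a divergence.

\subsection{The universal complex}
It is convenient to admit all Cartan connections, normal or not. Let $\A$ be the algebra of polynomials in the components of $(\nabla^\om)^r\ka$, $r\ge0$, modulo the identities which hold for every $\om$. Let $\m\subset\A$ be the ideal generated by these components. The element $E$ grades $\A$ by \emph{weight}, and $(\nabla^\om)^r\ka_j$ has weight $r+j+2>0$. Together with the components of $\om$, the algebra $\A$ generates a differential algebra
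\[
\C=\Lambda\g^*\ox\A
\]
of universal forms on $\G$. The differential preserves the ideals $\m^k\C$. It also preserves the powers of the ideal $\J$ generated by $\om_{-1}$.

Let $\C_0\subset\C$ consist of the $G_0$-invariant elements which do not involve $\om_0$. They are forms on $\G/G_0$, and $\C_0$ is a finite dimensional complex. Put
\[
\ep=(E,\om),\qquad t=d\ep\in\C_0\cap\J,\qquad \C_K=\C_0\oplus\ep\,\C_0 .
\]
The elements of $\C_K$ are forms on $\G/K$, and $\sigma^*\ep=0$ for each scale. Note that $t\J^n=0$.

\subsection{Normalization}\label{norm}
Let $\partial$ and $\partial^*$ be Kostant's differential and codifferential. We have $\g_{-1}^*\ox\g_0=(\g_{-1}^*\ox\kk)\oplus\partial\g_1$. So there is a linear equivariant map $\ka_{-1}\mapsto\phi_0\in\g_{-1}^*\ox\kk$, vanishing on harmonic elements, such that $\ka_{-1}+\partial\phi_0$ is harmonic. Locally, $\phi_0$ can be completed by some $\phi_1$ with values in $\g_{-1}^*\ox\g_1$ so that $\om'=\om+(\phi_0+\phi_1)\circ\om_{-1}$ is a Cartan connection. Then $\ka_0'$ is the sum of $\ka_0+\partial\phi_1$ and a polynomial in $\phi_0$, $\nabla^\om\phi_0$, $\ka_{-1}$. Since $\partial^*\partial$ is bijective on $\g_{-1}^*\ox\g_1$, exactly one completion is normal, and the components of its $\phi_1$ lie in $\m$.

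Substituting this normal $\om'$ for $\om$ defines an idempotent endomorphism $\nu$ of the differential algebra $\C$. It fixes $\om_{-1}$ and $\ep$, it preserves $\m$ and $\C_0$, and it is the identity modulo $\m\C$. The forms $\xi$ and $\nu\xi$ agree on all normal geometries.

\begin{lemma}\label{descent}
Up to divergences, the global invariants are exactly the forms $\sigma^*\xi$ with $\xi\in\C_K^n$ closed. The local invariants are exactly the forms $\sigma^*W$ with $W\in\C_0^n\cap\J^n$ closed.
\end{lemma}

\begin{proof}
If $u$ lies in the subbundle defined by a scale, the Taylor series of $f\circ s_u$ is $\sum_{r\ge2}f_r$, with arbitrary $f_r\in S^r\g_{-1}^*$. So the bundle of infinite jets of scales is $\G\times_K\prod_{r\ge2}S^r\g_{-1}^*$. Let $\D$ be the complex of those forms on it which are $G_0$-invariant and polynomial in $\C$, $f_r$ and $df_r$. Contracting the $f_r$ linearly to zero shows that $\C_K\subset\D$ induces an isomorphism in cohomology.

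By the commutation relations for constant vector fields, $(\nabla^\om)^rf(u)$ differs from $r!f_r$ by a polynomial in $\A$ and the lower $f_j$. Differentiating $\nabla^\om f=0$ along $\sigma$ gives $\mathsf P=-(\nabla^\om)^2f$, and $\nabla_x$ is the derivative along $\om^{-1}(x+\mathsf P(x))$. Hence the polynomials in $\A$ and the $f_r$ are the same as the polynomials in $\ka$, $\mathsf P$ and their covariant derivatives. For normal $\om$, these are in turn the polynomials in the torsion and curvature of $\nabla$ and their derivatives. Thus the horizontal elements of $\D$ restrict to natural forms. Conversely, a natural form evaluated on the normalization of $\om$ is a horizontal element of $\D$.

The form $\ep$ is the contact form which represents an infinitesimal change $\Upsilon$ of the scale. Its symmetrized total covariant derivatives are nonzero multiples of $\om_1,df_2,df_3,\dots$, modulo $\om_{-1}$, $\om_0$ and the preceding ones. So $\D=\bigoplus\D^{p,q}$ is a subcomplex of the variational bicomplex, with differentials $d_H$ and $d_V$. Here $\D^{p,q}$ consists of the universal $p$-forms which are alternating $q$-linear differential operators in functions $\Upsilon_1,\dots,\Upsilon_q$.

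For $q\ge1$, the differential $d_H$ is exact in all degrees $p<n$, cf.\ \cite{An,W}. Indeed, drop the condition of being alternating and filter by the order in $\Upsilon_1$. The leading part of $d_H$ is the Koszul differential on $\Lambda\g_{-1}^*\ox S\g_{-1}$, which has an equivariant homotopy below the top degree. We solve by induction on the order and alternate the solution.

Now let $L$ be a global invariant. Every germ of a structure occurs on $G/P$, since we may modify the Maurer--Cartan form near a point and then normalize. So the Euler--Lagrange expression of $L$ with respect to the scale vanishes identically, and integration by parts gives $d_VL\in d_H\D^{n-1,1}$. By exactness of the rows, $L$ is the $(n,0)$-component of a closed element of $\D^n$. This element has the form $\xi+d\beta$ with $\xi\in\C_K^n$ closed. Pulling back by a scale gives $L=\sigma^*\xi+d\beta^{n-1,0}$. The converse is Stokes' theorem.

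Finally, a local invariant is an element of $\D^{n,0}$ which is pulled back from $M$. So it is closed and independent of the $f_r$. Conversely, a closed $W\in\C_0^n\cap\J^n$ is horizontal and $P$-invariant, and so it descends to $M$.
\end{proof}

\section{Linearization}

From now on all Lie algebras are complexified. By a module we mean a $\g$-module which is a direct sum of finite dimensional irreducible $\g_0$-modules. The letter $\WW$ always denotes a finite dimensional module.

\subsection{Notation}\label{not}
The cohomology $H^*(\g,\g_0;V)$ is computed by the double complex $(\Lambda^p\g_{-1}^*\ox\Lambda^q\g_1^*\ox V)^{\g_0}$. Adjoining $\ep$ gives a complex which computes $H^*(\g,\kk;V)$, so there is the Gysin sequence
\[
H^j(\g,\g_0;V)\to H^j(\g,\kk;V)\to H^{j-1}(\g,\g_0;V)\xrightarrow{\ t\ }H^{j+1}(\g,\g_0;V).
\]
We use the following standard facts, see \cite{BW,K}.
\begin{enumerate}
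\item If $H^j(\g_1,V)=0$ for all $j<j_0$, then both relative cohomologies vanish below degree $j_0$. The same holds for $\g_{-1}$, and also for complexes of modules which are bounded below.
\item If the Casimir operator vanishes on $V$ and $\WW$ is irreducible and nontrivial, then $H^*(\g,\g_0;V\ox\WW)=0$.
\item $\HH=H^*(\g,\g_0;\CC)$ is the cohomology ring of the compact Hermitian symmetric space. It lives in even degrees, and we write $\HH_d$ for its part of degree $2d$. Poincar\'e duality holds, and $t^{n-2d}\colon\HH_d\to\HH_{n-d}$ is bijective for $2d\le n$ by the hard Lefschetz theorem. Hence $H^*(\g,\kk;\WW)=(\HH/t\HH)\ox\WW^\g$ in degrees $\le n$.
\item $(\Lambda^p\g_{-1}^*\ox H^q(\g_1,\WW))^{\g_0}$ equals $\HH_p\ox\WW^\g$ if $p=q$, and it is zero otherwise.
\end{enumerate}
We write $I=\bigoplus I^k$ and $I_0$ for the rings of invariant polynomials on $\g$ and $\g_0$.

\subsection{Closed two-forms}
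Let $\PP^j$ be the module of polynomial $j$-forms on the open cell $\g_{-1}\subset G/P$. The weight of a homogeneous form is $j$ plus the degree of its coefficients. The Casimir operator vanishes on $\PP^j$, by \cite{K}. Let $\Z\subset\PP^2$ be the closed forms, and let $\Z_r$ be those with coefficients of degree $r$. Denote by $M_j$ and $Z$ the graded duals of $\PP^j$ and $\Z$. There are exact sequences
\begin{equation}\label{res}
0\to\CC\to\PP^0\to\PP^1\to\Z\to0,\qquad 0\to Z\to M_1\to M_0\to\CC\to0 .
\end{equation}
The $M_j$ are sums of generalized Verma modules. So $M_j\ox V$ is free over $U(\g_{-1})$, and it has $\g_{-1}$-cohomology only in degree $n$. If $\g_{-1}$ acts locally nilpotently on $V$, then $\PP^j\ox V$ has $\g_{-1}$-cohomology only in degree zero. As a quotient of $M_2$, the module $Z$ has finite length and is generated by its part of weight two. We put
\[
N=Z\ox\g^* .
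\]

Let $\om^i$ be the components of $\om_{-1}$, and let $\Lambda$ be the exterior algebra on them. Put $\delta=\sum\om^i\,\partial/\partial x^i$, and let $\mu$ be the substitution $dx^i\mapsto\om^i$. Then
\begin{equation}\label{spencer}
\cdots\xrightarrow{\ \delta\ }\Lambda\ox\Z_1\xrightarrow{\ \delta\ }\Lambda\ox\Z_0\xrightarrow{\ \mu\ }\Lambda^{\ge2}\to0
\end{equation}
is exact. Indeed, \eqref{res} gives $H^p(\g_{-1},\Z)\cong\Lambda^{p+2}$. By weights, this cohomology sits in $\Lambda^p\ox\Z_0$, and $\mu$ maps it onto $\Lambda^{p+2}$.

\begin{lemma}\label{lin}
$\A$ is the polynomial algebra on the components of certain $\g_0$-invariant elements $y_r\in\m\ox\Z_r\ox\g$, $r\ge0$. They satisfy
\[
d\om=-\tfrac12[\om,\om]+\mu(y_0),\qquad dy_r=\delta y_{r+1}-\om_0\cdot y_r+p_r,
\]
where $p_r$ has coefficients in $\m\C$ and is a polynomial in $\om_{\pm1},y_0,\dots,y_r$. Moreover $\m/\m^2\cong N$. The quotients $\m^k\C_0/\m^{k+1}\C_0$ and $\m^k\C_K/\m^{k+1}\C_K$ are the complexes from \ref{not} with $V=S^kN$.
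\end{lemma}

\begin{proof}
We have $s_u^*\om=dx+a$, where the $\g$-valued one-form $a$ vanishes on the Euler vector field. Conversely, each such $a$ comes in this way from a Cartan connection near the origin. Thus $da$ is an arbitrary closed form, and it determines $a$. Let $y_r$ be its Taylor coefficients. The structure equation reads
\[
da+[dx,a]+\tfrac12[a,a]=\tfrac12(\ka\circ s_u)(dx+a_{-1},dx+a_{-1}).
\]
As $a(0)=0$, it shows that $(\nabla^\om)^r\ka(u)$ is the tensor of $r$th derivatives of $y_r$, plus a polynomial in $y_0,\dots,y_{r-1}$. This gives the first two claims.

An infinitesimal deformation of the Maurer--Cartan form is a one-form on $G/P$ with values in $G\times_P\g=G/P\times\g$. Its linearized curvature is its exterior derivative. So $\m/\m^2$ is dual to the jets of closed $\g$-valued two-forms, and the constant vector fields induce on it the module structure of $N$. They act by derivations on $\A$, and the term $\mu(y_0)$ raises the degree in $\m$. The last claim follows.
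\end{proof}

\section{Characteristic classes}

In this section the type of the AHS structure is still arbitrary. We write $\sim$ for equality in $H^*(\C_0)$.

\subsection{Characteristic forms}\label{char}
The form $\om_0$ is a principal connection on $\G\to\G/G_0$, with curvature $R=\ka_0-[\om_{-1},\om_1]$. Each $\chi\in I_0$ gives a closed form $\chi(R)\in\C_0$, whose class we call \emph{characteristic}. The polynomial $(E,\cdot)$ gives $t$, and we denote it by $t$ too. The transgression formula shows that
\[
\nu\chi(R)\sim\chi(R),\qquad \Phi(R)\sim\Phi(\ka)\quad\text{for }\Phi\in I.
\]

By the theorems of Borel and Chevalley, $I_0$ is a free $I$-module, and its quotient by the ideal generated by $\bigoplus_{k>0}I^k$ is $\HH$. We fix a graded linear section of $I_0\to\HH$, and so identify $I_0$ with $I\ox\HH$. The \emph{order} of $\chi\ne0$ is the least $k$ for which its component $\chi_k\in I^k\ox\HH$ is nonzero. To $\chi=\sum\Phi_i\ox c_i$ we assign the form
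\[
\hat\chi=\sum\Phi_i(\ka)\,c_i(R)\in\m^k\C_0,\qquad \hat\chi\sim\chi(R).
\]
If $\chi_k\in I^k\ox\HH_d$ with $2d<n$, then $t\chi$ has the same order as $\chi$, by \ref{not}(3).

We shall need to recognize nonzero characteristic classes in degrees above $n$. Integration over $M$ cannot do this, so we use an algebraic substitute.

\subsection{A test algebra}\label{test}
Let $\B=\Lambda\g^*\ox S\g^*$, with tautological $\g$-valued generators $\om$ (odd) and $X$ (even). Let $\J$ again be the ideal generated by $\om_{-1}$. It is nilpotent. Fix $b\in I_0$ without terms of degree less than two. The equation
\[
F=b(R),\qquad R=FX_0-[\om_{-1},\om_1],
\]
has a unique even solution $F\in\J$, because a change of $F$ by an element of $\J^j$ changes $b(R)$ by an element of $\J^{j+1}$. This solution lies in $\J^2$, is $\g_0$-invariant and does not involve $\om_0$. Define an odd derivation of $\B$ by
\[
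d\om=-\tfrac12[\om,\om]+FX,\qquad dX=-[\om,X].
\]
Direct computation gives $d^2X=0$ and $d^2\om=dF\,X$. Since $R=d\om_0+\frac12[\om_0,\om_0]$, we get $dR=dF\,X_0+[R,\om_0]$. By the invariance of $b$, it follows that $dF=dF\cdot b'_R(X_0)$, where $b'_R$ is the derivative of $b$ at $R$. The last factor lies in $\J$. Hence $dF=0$ and $d^2=0$.

\begin{lemma}\label{lift}
Let $\B'\subset\B$ be spanned by the monomials which involve $X$ but not $\om_0$. There is a $\g_0$-equivariant, parity preserving homomorphism of differential algebras $\psi\colon\C\to\B$ with $\psi(\om)=\om$ and $\psi(\m)\subset\B'$.
\end{lemma}

\begin{proof}
The $\Lambda$-module $\B'$ is free, so \eqref{spencer} stays exact after tensoring with $\B'$ over $\Lambda$. We choose even invariant elements $\psi(y_r)\in\B'\ox\Z_r\ox\g$ inductively. As $F\in\J^2$, we can solve $\mu\psi(y_0)=FX$.

Suppose that $\psi(y_0),\dots,\psi(y_r)$ have been chosen, and that $\Delta=d\psi-\psi d$ vanishes on $\om,y_0,\dots,y_{r-1}$. For the moment put $\psi(y_j)=0$ for $j>r$. Then
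\[
\eta=\Delta y_r=d\psi(y_r)+\om_0\cdot\psi(y_r)-\psi(p_r)
\]
has coefficients in $\B'$, because $\psi(y_r)$ is invariant. The map $\Delta$ is a derivation along $\psi$, and $\Delta d=-d\Delta$. Applying this identity to $y_{r-1}$ gives $\delta\eta=0$. If $r=0$, we apply it to $\om$ and get $\mu\eta=0$. So $\eta=\delta z$ with $z$ even and invariant. With $\psi(y_{r+1})=z$, the map $\Delta$ vanishes on $y_r$ as well.
\end{proof}

\begin{proposition}\label{indep}
Let $\chi\in I_0$ be nonzero, homogeneous of degree $m$ and of order $k$. If $2m\le n+2$ and $m+k\le n$, then $\hat\chi\notin d\C_0+\m^{k+1}\C_0$.
\end{proposition}

\begin{proof}
Suppose the contrary. Write $\chi_k=\sum\Phi_i\ox c_i$, with linearly independent $\Phi_i$ and with $c_i\in\HH_{m-k}$. The map $\psi$ takes $\C_0$ to the subcomplex $(\Lambda(\g/\g_0)^*\ox S\g^*)^{\g_0}$ of $\B$. We filter this subcomplex by the degree in $X$. The associated graded complex has cohomology $\HH\ox I$, which is even.

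By assumption, $\psi(\hat\chi)\equiv d\beta$ modulo terms of degree $>k$ in $X$, for some odd $\beta$. If the lowest term of $\beta$ has degree less than $k$, it is closed in the graded complex. Being odd, it is exact there, and we can remove it. So the term of degree $k$ in $\psi(\hat\chi)$ is exact in the graded complex. Since $\psi(\ka)=FX$, the class of this term is $\sum b^kc_i\ox\Phi_i$. Therefore $b^kc_i=0$ in $\HH$, for all $b\in\HH_{\ge2}$.

If $k=0$, this is already a contradiction. Otherwise we differentiate at $b=t^2$ and find $t^{2k-2}c_i\,\HH_{\ge2}=0$. The part of $\HH$ which pairs with $t^{2k-2}c_i$ is $\HH_{n+2-m-k}\subset\HH_{\ge2}$, so $t^{2k-2}c_i=0$. As $2k-2\le n-2(m-k)$, the Lefschetz theorem gives $c_i=0$ for all $i$, a contradiction.
\end{proof}

We call a closed $\xi\in\C_0^n$ \emph{rigid} if $\int_{G/P}\sigma^*\xi$ is constant along every deformation of the Maurer--Cartan form through Cartan connections. Here $\sigma$ may be any section of $G/G_0\to G/P$. Characteristic forms and exact forms are rigid. The next result is an analogue of Gilkey's theorem \cite{Gi} in Riemannian geometry.

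\begin{proposition}\label{gilkey}
All classes in $H^j(\C_0)$ with $j<n$, and all rigid classes in $H^n(\C_0)$, are characteristic.
\end{proposition}

\begin{proof}
Tensor the second sequence in \eqref{res} with $\g^*$ and take the $k$th graded symmetric power. For $k\ge1$ this gives a resolution
\[
0\to S^kN\to V^0\to\dots\to V^{2k}\to0,\qquad V^0=S^k(M_1\ox\g^*),\quad V^{2k}=S^k\g^* .
\]
For $i<2k$, the module $V^i$ has $\g_{-1}$-cohomology only in degree $n$. By \ref{not}(1), the connecting map
\[
H^{j-2k}(\g,\g_0;S^k\g^*)\to H^j(\g,\g_0;S^kN)
\]
is therefore onto for $j<n$. For $j=n$, its image is the kernel of the natural map to $H^n(\g_{-1},V^0)$.

Let $\xi\in\m^k\C_0^n$ be rigid. The image of its leading term in $H^n(\g_{-1},V^0)$ is a translation invariant density of degree $k$ in a $\g$-valued one-form $a$, taken modulo total derivatives. Deform the Maurer--Cartan form by $\lambda a$, where $a$ has compact support in the open cell. The integral of this density is the coefficient of $\lambda^k$ in $\int\sigma^*\xi$, so it vanishes. Hence the density is a total derivative, and the leading term of $\xi$ lies in the above kernel.

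Consequently, in both cases, the possible leading terms span a subspace of $H^j(\g,\g_0;S^kN)$ of dimension at most $\dim I^k\ox H^{j-2k}(\g,\g_0;\CC)$. For $k=0$ this bound is trivial. By Proposition \ref{indep}, the forms $\hat\chi$ of order $k$ supply that many independent leading terms. So we can raise $k$ by subtracting a form $\hat\chi$ and an exact form. The process stops because $\C_0$ is finite dimensional.
\end{proof}

\begin{corollary}\label{weyl}
Up to a divergence, each global invariant equals $\sigma^*\xi$ for a closed $\xi\in\C_0^n$.
\end{corollary}

\begin{proof}
Let $\alpha+\ep\beta$ be the closed form given by Lemma \ref{descent}. Then $d\beta=0$ and $t\beta\sim0$. By Proposition \ref{gilkey}, $\beta\sim\chi(R)$ for some $\chi$. If $\chi\ne0$, then $t\chi$ has degree $(n+1)/2$ and order at most $(n-1)/2$, contrary to Proposition \ref{indep}. So $\beta=d\gamma$, and $\alpha+\ep\beta+d(\ep\gamma)$ lies in $\C_0$.
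\end{proof}

\section{Cohomology computations}

Now the two groups of geometries have to be treated separately. The map $\nu$ induces an idempotent $\g$-endomorphism of $N$, and we denote its image by $N_0$.

\begin{proposition}\label{rankone}
For projective and conformal structures, $k\ge2$ and $q\ge1$, the space
\[
\bigl(\Lambda^{n-q}\g_{-1}^*\ox H^q(\g_1,S^kN_0)\bigr)^{\g_0}
\]
vanishes unless $2k+2q=n$. In that case its dimension is at most $\dim I^k\ox\HH_q$.
\end{proposition}

\begin{proof}
Let $Z^\vee$ be the contragredient of $Z$, that is, $\Z$ twisted by a Chevalley involution which exchanges $\g_1$ and $\g_{-1}$. Put $N^\vee=Z^\vee\ox\g^*$. The first sequence in \eqref{res} yields a left resolution of $S^kN^\vee$ of length $2k$. Its last term is $S^k\g^*$, and its other terms have $\g_1$-cohomology only in degree zero. So
\[
H^q(\g_1,S^kN^\vee)\cong H^{q+2k}(\g_1,S^k\g^*)\qquad(q\ge1).
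\]
By \ref{not}(4) and Poincar\'e duality, the proposition holds with $N^\vee$ in place of $N_0$.

Let $Z'\subset Z$ be the largest submodule with no part of weight two. Then $Z/Z'$ is a direct sum of irreducible highest weight modules, so it is isomorphic to its contragredient. If $Z'\ne0$, its part of lowest weight $w$ is killed by $\g_1$. As $Z\subset M_1$, this part defines an invariant differential operator of order $w-1\ge2$ on the one-forms on $G/P$, with values in a completely reducible bundle. Such operators are classified \cite{BC,ES}. There are none for projective structures, and none for conformal structures of odd dimension. For conformal structures of even dimension there is only the one of order $n-2$, with values in $(n-1)$-forms. Thus $Z'$ vanishes in weights $\le n-2$, and the composition $Z\to Z/Z'\cong(Z/Z')^\vee\to Z^\vee$ is bijective in those weights. It induces a $\g$-homomorphism $\iota\colon N\to N^\vee$ which is bijective in weights $\le n-3$.

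Define $\pi\colon N^\vee\to N_0$ to be $\nu\iota^{-1}$ in weights $\le n-3$, and zero in higher weights. All weights of $N^\vee$ are positive. So a monomial in $S^kN^\vee$ of weight $\le n-1$ either has all its factors of weight $\le n-3$, or it has a factor of weight one. Such a factor is killed by $\g_1$. It is also killed by $\pi$, since our normal connections have $\ka_{-1}=0$, so that $N_0$ has no part of weight one. Hence, in weights $\le n-1$, the map $S^k\pi$ commutes with $\g_1$ and is a left inverse of $S^k\iota$ on $S^kN_0$.

The cochains which compute the space in the statement have coefficients of weight at most $n-2q+1\le n-1$. So this space is a direct summand of the corresponding one for $N^\vee$.
\end{proof}

\subsection{Three series of structures}\label{series}
For the rest of this section, the complexified grading is one of the following. In each case we fix an integer $e$.
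\begin{itemize}
\item[(G)] $\g=\mathfrak{sl}(p+q)$, and $\g_{-1}$ consists of the $p\times q$ matrices. Here $3\le p\le q$, the dimension $n=pq\ge16$ is even, and $e=2$.
\item[(L)] $\g=\mathfrak{sp}(2r)$ and $\g_{-1}=S^2\CC^r$. Here $r\ge8$, $4\mid n$, and $e=3$.
\item[(S)] $\g=\mathfrak{so}(2r)$ and $\g_{-1}=\Lambda^2\CC^r$. Here $r\ge8$, $4\mid n$, and $e=3$.
\end{itemize}
We always have $\HH_1=\CC t$. In (L) and (S) the algebra $\kk$ is simple, so $\HH_2=\CC t^2$ as well. By \ref{not}(3),
\begin{equation}\label{gap}
H^i(\g,\kk;\CC)=0\qquad\text{for }0<i<2e.
\end{equation}

The orbits of the complex group $G_0$ on $Y=\g_1^*$ are the sets of matrices of fixed rank. In Appendix A we check that for nonzero orbits $O_1,\dots,O_j$,
\begin{equation}\label{codim}
\operatorname{codim}\bigl(\{v_1+\dots+v_j=0\}\subset O_1\times\dots\times O_j\bigr)\ \ge\ \min(n,\,2j+2e-2).
\end{equation}
The case $j=2$, $O_1=O_2$ shows that every nonzero orbit has dimension greater than $2e$.

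\subsection{Local cohomology}
The algebra $\OO=U(\g_1)$ is the ring of polynomials on $Y$. The module $\Z$ has finite length, so it is finitely generated over $\OO$. Let $h^j$ be its $j$th local cohomology at $0\in Y$. We refer to \cite{BH} for the commutative algebra used below.

We need a version of $h^j$ which carries an action of $\g$. For a module $V$, the vectors killed by a power of $\g_1$ form a submodule $\Gamma V$. Choose an injective resolution $\Z\to\mathcal I$ in our category of modules, and put $T=\Gamma\mathcal I$. Induction from $\g_0\oplus\g_1$ is exact, so injective modules have no higher $\g_1$-cohomology. Hence they have no higher $\operatorname{Ext}_\OO$ from modules of finite length supported at $0$, and no higher local cohomology. Thus $T$ is a complex of $\g$-modules with cohomology $h^j$. The Casimir operator is homotopic to zero on $\mathcal I$, so it vanishes on $h^j$.

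\begin{lemma}\label{cone}
Let $l=1$ or $2l\ge n+2-2e$. Then the cone $Q$ of $T^{\ox l}\to\mathcal I^{\ox l}$ satisfies $H^j(\g_1,Q\ox\WW)=0$ for all $j<n$.
\end{lemma}

\begin{proof}
Since $\WW$ is filtered by trivial $\g_1$-modules, we may assume $\WW=\CC$. Regard $\Z^{\ox l}$ as a coherent sheaf $\mathcal F$ on $Y^l$, and put $U=Y^l\setminus\{0\}$. By the K\"unneth formula, $T^{\ox l}$ computes the local cohomology of $\mathcal F$ at the origin. So $Q$ represents $R\Gamma(U,\mathcal F)$. Therefore $H^*(\g_1,Q)$ is the hypercohomology on $U$ of the Koszul cochain complex of $\mathcal F$, taken with respect to the $n$ components of $v_1+\dots+v_l$.

It suffices to show that this Koszul complex is exact on $U$ below degree $n$. By \cite[1.2.10, 1.6.17]{BH}, this holds if $\operatorname{depth}\mathcal F_z\ge n$ at each scheme point $z$ of $U\cap\{\sum v_i=0\}$. For $l=1$ there are no such points.

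The support of $\operatorname{Ext}^i_\OO(\Z,\OO)$ is a union of orbits of codimension at least $i$. So along a nonzero orbit $O$, the projective dimension of $\Z$ is at most $\operatorname{codim}O$. It also follows that $\operatorname{Ext}^{n-j}_\OO(\Z,\OO)$ is supported at the origin for $j\le2e$. By local duality, $h^j$ is then finite dimensional. Since the Casimir operator vanishes on it, we conclude that
\begin{equation}\label{triv}
h^j\text{ is a finite dimensional trivial $\g$-module for }j\le2e .
\end{equation}
In particular $h^0=0$, because $h^0\subset\Z$ and $\Z$ has no weight zero. We also have $h^1=0$. This is part of Lemma \ref{odd} below, whose proof uses only \eqref{triv}, $h^0=0$ and the case $l=1$. So the projective dimension of $\Z$ at $0$ is at most $n-2$.

Now $z$ lies in a product $O$ of $l$ orbits, of which $j\ge1$ are nonzero. Projective dimensions add in external tensor products, so that of $\mathcal F_z$ is at most $\operatorname{codim}O-2(l-j)$. The Auslander--Buchsbaum formula and \eqref{codim} give
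\[
\operatorname{depth}\mathcal F_z\ \ge\ \operatorname{codim}(z\text{ in }O)+2(l-j)\ \ge\ \min(n,\,2l+2e-2)=n .\qedhere
\]
\end{proof}

\begin{lemma}\label{odd}
$h^j=0$ for all odd $j<2e$.
\end{lemma}

\begin{proof}
The $\g_{-1}$-cohomology of $\PP^j$ consists of the constant forms, in degree zero. By weights, $H^i(\g,\g_0;\PP^j)=0$ for $i\ne j$. So the complexes $\PP^{\ge2}$, $\PP^\bullet$ and $\PP^{\le1}$ have only even hypercohomology. The first two are resolutions of $\Z$, placed in degree two, and of $\CC$. Hence $H^i(\g,\g_0;\Z)$ embeds into $H^{i+2}(\g,\g_0;\CC)$, compatibly with multiplication by $t$. As $2e<n$, the Gysin sequence and the Lefschetz theorem give $H^j(\g,\kk;\Z)=0$ for odd $j<2e$.

By the case $l=1$ of Lemma \ref{cone}, the spectral sequence $E_2^{i,j}=H^i(\g,\kk;h^j)$ converges to $H^{i+j}(\g,\kk;\Z)$ in total degrees below $n$. Let $j<2e$ be odd. By \eqref{triv}, $E_2^{0,j}=h^j$, and the differentials leaving it take values in subquotients of $H^i(\g,\kk;\CC)\ox h^{j+1-i}$, $2\le i\le j+1$. For $i\le j$ the first factor vanishes by \eqref{gap}. For $i=j+1$ the second factor is $h^0=0$. So $h^j$ is a quotient of $H^j(\g,\kk;\Z)=0$.
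\end{proof}

\begin{theorem}\label{van}
In the cases {\rm(G), (L), (S)}, we have $H^{n+2}(\g,\kk;S^lN)=0$ whenever $2l\ge n+2-2e$.
\end{theorem}

\begin{proof}
The module $S^lN$ is a direct summand of $Z^{\ox l}\ox\WW^*$, where $\WW=\g^{\ox l}$. Since $\dim\g/\kk=2n+1$, Poincar\'e duality reduces the claim to
\[
H^{n-1}(\g,\kk;\Z^{\ox l}\ox\WW)=0 .
\]
By Lemma \ref{cone} and \ref{not}(1), we may replace $\Z^{\ox l}$ by $T^{\ox l}$. So it is enough to show that
\[
H^i(\g,\kk;h^{j_1}\ox\dots\ox h^{j_l}\ox\WW)=0\qquad\text{if }i+j_1+\dots+j_l=n-1 .
\]
Suppose that the coefficient module is nonzero. Then all $j_a\ge2$, and so all $j_a\le n-1-2(l-1)<2e$. By \eqref{triv} and Lemma \ref{odd}, the $h^{j_a}$ are trivial modules and the $j_a$ are even. As $n$ is even, $i$ is odd and less than $n$. The group vanishes by \ref{not}(3).
\end{proof}

\section{Global invariants}

\begin{theorem}\label{main1}
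Every global invariant of projective structures in dimension $n\ge2$ is the sum of a local invariant and a divergence. The same holds for conformal structures in dimension $n\ge3$, up to a constant multiple of the Pfaffian if $n$ is even.
\end{theorem}

\begin{proof}
By Corollary \ref{weyl}, we may assume that the invariant is $\sigma^*\xi$ with $\xi\in\C_0^n$ closed. The space $H^n(\g,\g_0;\CC)$ is spanned by characteristic classes, and $H^n(\g,\g_0;N)=0$ by \ref{not}(2). So after subtracting a characteristic form and an exact form, we have $\xi\in\m^2\C_0$. Replacing $\xi$ by $\nu\xi$, we may assume that $\xi$ lies in the complex $\C'=\nu(\m^2\C_0)$.

Put $\bar\C=\C'/(\C'\cap\J^n)$. Filter this complex first by the powers of $\m$ and then by those of $\J$. By Lemma \ref{lin}, the cohomology of the graded pieces in total degree $n$ consists of the spaces in Proposition \ref{rankone}. Hence
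\[
\dim H^n(\bar\C)\le\dim\mathbb U,\qquad
\mathbb U=\bigoplus_{k\ge2,\ q\ge1,\ 2k+2q=n}I^k\ox\HH_q .
\]

We claim that the map $\mathbb U\to H^n(\bar\C)$, $\chi\mapsto\nu\hat\chi$, is injective. If $\chi$ lies in its kernel, then $\chi(R)$ is cohomologous to an element of $\J^n$, and so $t\chi(R)\sim0$. But for $\chi\ne0$, the polynomial $t\chi$ has degree $n/2+1$ and order at most $n/2-1$. This contradicts Proposition \ref{indep}.

So the map is bijective, and $\xi=\nu\hat\chi+W+d\beta$ with $W\in\J^n$. The form $W$ is closed, so it is a local invariant by Lemma \ref{descent}. We have shown that the given global invariant is decomposable.

Finally, $\sigma^*\chi(R)$ depends only on the restriction of $\chi$ to $\kk$. Every invariant polynomial of degree $n/2$ on $\mathfrak{sl}(n)$ is the restriction of some $\Phi\in I$. The same is true for $\mathfrak{so}(n)$, up to a multiple of the Pfaffian. Now $\Phi(R)\sim\Phi(\ka)$, and $\Phi(\ka)$ is a local invariant.
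\end{proof}

If the global invariant is natural for a larger structure group with finitely many components, we may average its decomposition over the components. For the full conformal group, this recovers the theorem of Alexakis.

\subsection{A construction of global invariants}\label{constr}
Consider one of the cases in \ref{series}, and put
\[
k=\tfrac n2+1-e .
\]
Let $c\in I_0$ be the polynomial $\tr A^e$. Here $A$ denotes the component in $\mathfrak{sl}(p)$ in case (G), and the component in $\kk=\mathfrak{sl}(r)$ in the other two cases.

For $\Phi\in I^k$, the form $\Phi(\ka)c(R)$ is a closed element of $\m^k\C_0$ of degree $n+2$. By Lemma \ref{lin} and Theorem \ref{van}, $H^{n+2}(\m^k\C_K)=0$. So $\Phi(\ka)c(R)=d(\alpha+\ep\,\xi_\Phi)$ for some $\alpha,\xi_\Phi\in\m^k\C_0$, which we choose linearly in $\Phi$. Separating the terms with and without $\ep$, we get
\begin{equation}\label{div}
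d\xi_\Phi=0,\qquad t\,\xi_\Phi\sim(\Phi c)(R).
\end{equation}
Thus $L_\Phi=\sigma^*\xi_\Phi$ is a global invariant. Since $\xi_\Phi$ is a closed form on $\G/G_0$, the same integral is obtained from every connection belonging to the structure, whether or not it preserves a scale.

Let $\mathbb V\subset I^k$ be spanned by the products of the polynomials $\tr X^j$, with traces taken in the defining representation. Here $2\le j\le p$ in case (G), while $j$ is even and $2\le j\le r-1$ in cases (L) and (S). The dimension of $\mathbb V$ is the number of partitions of $k$ into such parts. It is positive, and it tends to infinity with $n$.

\begin{theorem}\label{main2}
Consider any real form of the structures {\rm(G), (L), (S)}, and let $0\ne\Phi\in\mathbb V$. Then the global invariant $L_\Phi$ is not decomposable. More strongly, there is no local invariant $W$ for which $\int_{G/P}(L_\Phi-W)$ is constant under all deformations of the flat structure.

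In particular, the decomposable global invariants have codimension at least $\dim\mathbb V$ in the space of all global invariants.
\end{theorem}

\begin{proof}
Characteristic numbers are constant under deformations, so it suffices to prove the stronger statement. Suppose that $W$ exists, and view it as an element $W=\nu W$ of $\C_0^n\cap\J^n$. Then $\nu\xi_\Phi-W$ is rigid. By Proposition \ref{gilkey}, $\nu\xi_\Phi-W\sim\chi(R)$ for some $\chi\in I_0$. We multiply by $t$, and we use $tW=0$, \eqref{div} and \ref{char}. The result is
\[
(\Phi c-t\chi)(R)\sim0 .
\]
The polynomial $\Phi c-t\chi$ has degree $n/2+1$. By Proposition \ref{indep}, it is zero or its order is at least $n/2$. So it lies in $tI^{n/2}\oplus I^{n/2+1}$. Restricting to $\kk$, where $t$ vanishes, we obtain
\begin{equation}\label{restr}
\Phi c=\Phi'\quad\text{on }\kk,\qquad\text{for some }\Phi'\in I^{n/2+1}.
\end{equation}

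In case (G), the Cartan subalgebra of $\kk$ has coordinates $x_1,\dots,x_p$, $z_1,\dots,z_q$ with $\sum x_i=\sum z_i=0$, and $c=\sum x_i^2$. Its hyperplane $x_1+x_2=z_1+z_2$ is preserved by the element of the Weyl group of $\g$ which exchanges $(x_1,x_2)$ with $(z_1,z_2)$. This element fixes $\Phi$ and $\Phi'$. So \eqref{restr} gives
\[
\Phi\cdot(x_1^2+x_2^2-z_1^2-z_2^2)=0
\]
on the hyperplane, and therefore $\Phi$ vanishes on it. The hyperplane contains the subspace $z=(x,0)$, on which $\tr X^j=2\sum x_i^j$. For $2\le j\le p$ these polynomials are algebraically independent. Hence $\Phi=0$.

In cases (L) and (S), the Cartan subalgebra of $\g$ has coordinates $x_1,\dots,x_r$. That of $\kk$ is given by $\sum x_i=0$, and $c=\sum x_i^3$ there. The Weyl group contains an element which acts as $-1$ on the hyperplane $x_r=0$. The degree of $\Phi'$ is odd, so $\Phi'$ vanishes on this hyperplane. By \eqref{restr}, $\Phi$ vanishes on the subspace $x_r=\sum x_i=0$. There the power sums of degrees $2,\dots,r-1$ are algebraically independent, and again $\Phi=0$.
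\end{proof}

For example, take the almost Grassmannian structures of type $(4,4)$, so that $n=16$ and $k=7$. The polynomials $\tr X^4\tr X^3$ and $\tr X^3(\tr X^2)^2$ give two global invariants which are independent modulo the decomposable ones.

\subsection{Remarks}\label{rem}
In case (G), the forms $\xi_\Phi$ lie in $\m^{n/2-1}\C_0$, and no counterexample lies deeper in this filtration. Indeed, for $2l\ge n$ the complex $T^{\ox l}$ has no cohomology below degree $n$. Lemma \ref{cone} and duality then give $H^q(\g_1,S^lN)=0$ for all $q>0$. As in the proof of Theorem \ref{main1}, it follows that every closed $n$-form in $\m^{n/2}\C_0$ is the sum of a local invariant and an exact form.

We have not decided the question for the AHS structures outside Theorems \ref{main1} and \ref{main2}. Among them are the almost quaternionic structures in dimensions at least eight, the two exceptional structures, and the members of the three series in \ref{series} whose dimension is small or does not satisfy the divisibility condition.

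\appendix
\section{The dimension count}

We prove \eqref{codim}. In each case we write the matrices $v_i$ as products of matrices of full rank. This parametrizes $O_1\times\dots\times O_j$ by an open set in a vector space, with fibers of constant dimension. So codimensions may be computed in that vector space.

\subsection{Grassmannian case}
Write $v_i=A_iB_i$, and let $\rho\ge j$ be the sum of the ranks. The equation becomes $AB=0$, where $A$ is a $p\times\rho$ matrix and $B$ is a $\rho\times q$ matrix. Let their ranks be $a,b\ge1$, so that $s=\rho-a-b\ge0$. The solutions with these ranks have codimension
\[
(p-a)(\rho-a)+(q-b)(\rho-b)+ab=n-(p-a)(q-b)+s(p+q-a-b).
\]
If $a=p$ or $b=q$, this is at least $n$. Otherwise it exceeds $2\rho$ by at least $(p-2)b+(q-2)a-ab$. This function is affine in each variable, so its minimum on $[1,p-1]\times[1,q-1]$ is attained at a corner. The values at the corners are
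\[
p+q-5,\quad (p-2)(q-1)-1,\quad (p-1)(q-2)-1,\quad (p-2)(q-2)-1 .
\]
Under the assumptions in (G), each of them is at least $2=2e-2$.

\subsection{Lagrangian case}
Write $v_i=A_iA_i^T$, and let $\rho\ge j$ be the sum of the ranks. The equation says that the rows of an $r\times\rho$ matrix span an isotropic subspace of $\CC^\rho$. Let $a\ge1$ be its dimension, and put $s=\rho-2a\ge0$ and $b=r-a$. The codimension is
\[
(r-a)(\rho-a)+\tfrac12a(a+1)=n-\tfrac12b(b+1)+bs .
\]
This is at least $n$ if $b=0$, or if $b=1$ and $s\ge1$. In all other cases $bs\ge2s$, and the codimension exceeds $2\rho$ by at least $\frac12a(2r-a-7)$. This function of $a$ is concave. At $a=1$ and $a=r-1$ its values are $r-4$ and $\frac12(r-1)(r-6)$. Both are at least $4=2e-2$.

\subsection{Spinorial case}
Write $v_i=A_iJ_iA_i^T$ with standard symplectic matrices $J_i$, and let $2\rho\ge2j$ be the sum of the ranks. The rows of an $r\times2\rho$ matrix now have to span an isotropic subspace of a symplectic space. Let $a\ge1$ be its dimension, and put $s=\rho-a\ge0$ and $b=r-a$. The codimension is
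\[
(r-a)(2\rho-a)+\tfrac12a(a-1)=ab+\tfrac12a(a-1)+2bs .
\]
For $b=0$ this equals $n$. Otherwise it exceeds $2\rho$ by at least $\frac12a(2r-a-5)$. This function is again concave, and at $a=1$ and $a=r-1$ its values are $r-3$ and $\frac12(r-1)(r-4)$. Both are at least $4$.

\end{document}
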